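# Breathers of the cubic Klein–Gordon equation with a smooth compactly supported potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $u_{tt}-\Delta u+u+Vu=u^3$ in $\mathbb R^d$, $d\ge1$. We prove that the potentials for which it has a real, exponentially localized, time-periodic solution are dense, in every $C^m$ norm, in the set of radial functions of class $C_0^\infty(\mathbb R^d)$. In particular, such solutions exist for some arbitrarily small nonnegative potentials.

&nbsp;

This paper deals with the equation
$$u_{tt}-\Delta u+u+V(\mathbf x)u=u^3,\qquad \mathbf x\in\mathbb R^d,\tag{1}$$
where $V\in C_0^\infty(\mathbb R^d)$ is real. By a breather we mean a real nonstationary time-periodic solution of finite energy.

All but finitely many harmonics of a breather lie in the continuous spectrum, and none of them may radiate. This imposes infinitely many conditions. They hold for the sine-Gordon equation, but small breathers are typically lost when its nonlinearity is changed [1]–[3] (see also [4]). For equations with a decaying potential, Sigal [5] and Soffer and Weinstein [6] showed that a nonlinearity generically destroys the periodic solutions of the linear problem.

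Positive results are known on the line for specially designed periodic and perturbed periodic media, in which every harmonic falls into a spectral gap [7], [8]. In higher dimensions, periodic solutions were constructed in [9], [10], but they decay only like radiation and are not shown to belong to $L_2$. The localized solutions of [11] use the kernel of the curl operator in a vector equation. The existence of strongly localized breathers of scalar wave equations for $d\ge2$ is stated as an open question in [10]; see also the list of problems in [12].

We answer this question for equation (1), in every dimension, with a potential that is smooth, compactly supported and as small as we please (Theorem 3). The breather is concentrated near a large sphere. We solve the equation inside and outside a spherical shell and join the two solutions by choosing the potential in the shell. The main difficulty is that the harmonics decay exponentially, at a rate that depends on $\mathbf x$ and on the unknown potential. We make this rate one of the unknowns and solve the joining problem in a complex domain determined by it.

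Let $\omega\in(0,1)$ be the frequency and set $\kappa^2=\omega^{-2}-1$. We replace $u(t,\mathbf x)$ by $\omega u(\omega t,\omega\mathbf x)$, denote the new radial variable by $r$, and put $x=r-R$, where $R$ is large. For radial functions, (1) becomes
$$u_{tt}-u_{xx}-\rho u_x+Qu=u^3,\qquad \rho=\frac{d-1}{R+x},\qquad Q=\omega^{-2}(1+V).\tag{2}$$
The indices $j,k,l$ always run over the positive odd integers. We look for solutions
$$u=4\sqrt2\sum_k u_k(x)\sin kt.\tag{3}$$
With the convention $u_{-k}=-u_k$, equation (2) reads
$$u_k''+\rho u_k'+(k^2-Q)u_k=8\sum_{k_1+k_2+k_3=k}u_{k_1}u_{k_2}u_{k_3},\tag{4}$$
where the sum is over odd integers of both signs.

Given a function $\tau(x)$, we write
$$p=\tau',\quad P=1+p^2,\quad E=e^{-2\tau},\quad a_k=e^{k\tau}u_k,\quad v_k=e^{k\tau}u_k'.$$
Then (4) takes the form
$$a_k'=v_k+kpa_k,\qquad v_k'=(kp-\rho)v_k-(k^2-Q)a_k+N_k,\tag{5}$$
$$N_k=8(a*a*a)_k-24\sum_lE^la_l(a*a)_{k+l}+24\sum_{m=2,4,\dots}E^m(a*a)_m\,a_{k+m},$$
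where $*$ is convolution over positive indices.

Let $\mathfrak h$ be the space of sequences with $\|b\|^2=\sum k^2|b_k|^2<\infty$. We use the same symbol for other index sets. Convolution is continuous in $\mathfrak h$, and by Hardy's inequality the tails $\sum_{j>k}b_j$ form a sequence in $\ell_2$. Suppose that $a_k=A+b_k$, where $A\in\mathbb C$, $b\in\mathfrak h$, and that $|E|<1$. Since $(1*1)_m=m/2$ and $(1*1*1)_k=(k^2-1)/8$, we get
$$N_k=A^3(k^2-1)+12A^2(Wb)_k+k\Lambda+\mathcal R_k,\tag{6}$$
$$(Wb)_k=\sum_{j<k}(k-j)b_j,\qquad \Lambda=-12A^2\sum_lE^la_l.$$
Here $\mathcal R$ is the sum of a constant sequence and a sequence in $\ell_2$. Both summands are holomorphic in $(A,E,b)$ and are $O(|E|+\|b\|^2)$ for small $E,b$. If $b=0$, then
$$\Lambda=-\frac{12A^3E}{1-E^2},\qquad \mathcal R_k=-\frac{12A^3E}{(1+E)^2}.$$

We begin with an exact one-dimensional solution, whose potential does not have compact support. It is found by matching poles in complex time, as in the singular manifold method [13].

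**Theorem 1.** *For every small $\kappa>0$ there are even real analytic functions $\tau_0(x)$ and $V_0(x)$ such that*
$$U=\sqrt{2(1+\tau_0'^2)}\left(\frac1{\sin(t-i\tau_0)}+\frac1{\sin(t+i\tau_0)}\right)\tag{7}$$
*satisfies (2) with $\rho=0$ and $Q=Q_0:=1+\kappa^2+V_0$. Moreover, $\tau_0''>0$, $\tau_0'(+\infty)=\kappa$,*
$$\eta:=e^{-2\tau_0(0)}=\frac{\kappa^2}{12}+O(\kappa^4),\qquad V_0>0,\qquad |V_0^{(m)}|\le C_me^{-4\tau_0}\quad(m\ge0).$$

Proof. Function (7) corresponds to $a_k=A=\sqrt P$. By (6), both sides of (4), multiplied by $e^{k\tau}$, are then quadratic polynomials in $k$ with the same leading coefficient. The other two coefficients agree if
$$p'=PH,\qquad H=\frac{12PE}{(1-E^2)(3P-2)},\qquad Q=P+\frac{12PE}{(1+E)^2}+\frac{A''}A.\tag{8}$$
Along a solution of the first equation, $dP/dE=-PH/E$. The solution of the latter equation with $P|_{E=0}=1+\kappa^2$ is analytic in $(E,\kappa^2)$ near the origin. It equals $1$ at a point $E=\eta=\kappa^2/12+O(\kappa^4)$. Hence the solution $\tau_0$ of $p'=PH$ with $E(0)=\eta$, $p(0)=0$ is global, even and convex, and $p\to\kappa$ at $+\infty$.

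Regard $P$ and $H$ as functions of $E$. Since $A'/A=pH$, we have
$$Q_0=P+\frac{12PE}{(1+E)^2}+(2P-1)H^2-2(P-1)E\frac{dH}{dE}.$$
At $E=0$ this equals $1+\kappa^2$, and its derivative in $E$ equals
$$\frac{12P}{3P-2}\bigl[-P+(3P-2)-2(P-1)\bigr]=0.$$
For $\kappa=0$ we have $P=1-12E-72E^2+\dots$, and the four terms contribute $-72-168+144+288=192$ to the coefficient of $E^2$. Thus $V_0=E^2(192+O(\eta))$. The bounds for the derivatives follow from $E'=-2pE$ and (8). ∎

We write $p_0=\tau_0'$. Our next aim is to diagonalize the principal part of (5) near (7). From now on $p$ is a small complex number and $A=\sqrt P$. The index $n$ runs over the odd integers with $|n|\ge3$, and in formulas containing $n$ we put $k=|n|$. Set
$$\nu_n=\operatorname{sgn}n\,\sqrt{k^2-1},\qquad \xi_n=kp+i\operatorname{sgn}n\,\sqrt{k^2-P},$$
$$z_n=k-\frac{p\xi_n}P,\qquad \alpha_n=\frac6{(z_n+1)(z_n+2)},\qquad \alpha_k^0=\frac6{(k+1)(k+2)}.$$
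Consider the following triangular operator on pairs of sequences indexed by $j$:
$$\mathcal A(a,v)=\bigl(v+jpa,\ \ jpv-(j^2-P)a+12PWa\bigr).$$
Let $\varphi_n(j)=0$ for $j<k$, $\varphi_n(k)=1$, and $\varphi_n(j)=\alpha_n(j-p\xi_n/P)$ for $j>k$. Then $(\varphi_n,(\xi_n-jp)\varphi_n)$ is an eigenvector of $\mathcal A$ with eigenvalue $\xi_n$. Indeed, for $j=k+2m$ the eigenvalue equation is
$$m(m+z_n)\varphi_n(k+2m)=6\sum_{s=0}^{m-1}(m-s)\varphi_n(k+2s),$$
and both sides equal $\alpha_nm(m+z_n)(2m+z_n)$.

We remove the growing part of this eigenvector by means of the pairs
$$e_0=(0,1),\qquad e_1=(j,-pj^2),\qquad e_2=\Bigl(-\frac pP,\ \frac{1+2p^2}Pj\Bigr).$$
Namely, we put
$$\Theta_n=(\varphi_n,(\xi_n-jp)\varphi_n)-\alpha_ne_1-\alpha_n\xi_ne_2,$$
so that $\Theta_n(j)=(0,-p\alpha_n\xi_n^2/P)$ for $j>k$. The operator $W$ takes the sequences $1$ and $j$ to $(j^2-1)/4$ and $(j^3-j)/12$. Therefore $\mathcal Ae_1=0$, $\mathcal Ae_2=e_1+2pe_0$, and
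$$\mathcal A\Theta_n=\xi_n\Theta_n+\alpha_n\xi_n^2e_2-2p\alpha_n\xi_ne_0.\tag{9}$$

For $y=(y_n)\in\mathfrak h$ we write
$$\Theta y=\sum y_n\Theta_n=(b,\tilde v),\qquad L_1=\sum\alpha_n\xi_ny_n,\qquad L_2=\sum\alpha_n\xi_n^2y_n.$$
Series in $\Theta_n$ are understood coordinatewise; note that $\Theta_n(j)=O(1/k)$ for fixed $j$. We also need the Hilbert spaces
$$\mathcal F=\mathfrak h\oplus\mathbb C\cdot(1/n)_n,\qquad \mathcal G=(\mathfrak h\times\ell_2)\oplus\mathbb Ce_0.$$

**Lemma 1.** *For small $p$ the operator $\Theta:\mathcal F\to\mathcal G$ is an isomorphism depending holomorphically on $p$. For $y\in\mathfrak h$ we have*
$$\Theta y=Sy-\frac pPL_2e_0,\qquad (1+3p^2)L_2=12P^2\sum_jb_j,\tag{10}$$
*where $S:\mathfrak h\to\mathfrak h\times\ell_2$ is an isomorphism. If $p=0$, then $\Theta^{-1}e_0=\mu$, where*
$$\mu_n=\frac{i(k+1)}{4(k-2)\nu_n}.$$

Proof. By definition,
$$(\Theta f)(j)=\sum_{|n|=j}f_n(1,\xi_n-jp)-e_1(j)\sum_{|n|\ge j}\alpha_nf_n-e_2(j)\sum_{|n|\ge j}\alpha_n\xi_nf_n-\frac pPe_0\sum_{|n|<j}\alpha_n\xi_n^2f_n.$$
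For $n=\pm k$ we have
$$\xi_n=(p\pm i)k+O(k^{-1}),\quad \alpha_n=6(1\pm ip)^2k^{-2}+O(k^{-3}),\quad \alpha_n\xi_n^2=-6P^2+O(k^{-1}).$$
Hardy's inequality now shows that $\Theta:\mathfrak h\to\mathcal G$ is bounded and gives the first formula in (10). The second follows by comparing the coefficients of $j$ in (9) for large $j$.

Let $f_n=1/n$. In the last sum the leading terms for $n=\pm k$ cancel, so the second component of $\Theta f$ is a constant plus $O(1/j)$. In the first component the indices of the two signs contribute $\mp(1+3p^2)/(2j)+O(j^{-2})$, so this component is $O(j^{-2})$. Thus $\Theta:\mathcal F\to\mathcal G$ is bounded and holomorphic in $p$. It remains to prove invertibility for $p=0$.

In this case $\Theta_n=(\psi_k,i\nu_n\psi_k)$, where $\psi_k(j)=\delta_{jk}-\alpha_k^0j$ for $j\le k$ and $\psi_k(j)=0$ for $j>k$. Since $\sum_{j\le k}j^2=k/\alpha_k^0$, each $\psi_k$ is orthogonal to the sequence $(j)$. Hence the $\psi_k$, $k\ge3$, are mutually orthogonal in $\ell_2$, and
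$$\sum_j\psi_k(j)^2=\frac{(k-1)(k-2)}{(k+1)(k+2)},\qquad \sum_j\psi_k(j)=-\frac{k-1}{2(k+2)}.$$
A sequence orthogonal to all $\psi_k$ is a multiple of $(j)\notin\ell_2$, so the $\psi_k$ form a basis of $\ell_2$. If $b\in\mathfrak h$, its scalar products $b_k-\alpha_k^0\sum_{j\le k}jb_j$ with them belong to $\mathfrak h$, again by Hardy's inequality. Therefore $S$ is invertible.

The coefficient of $e_0$ in $\Theta(1/n)$ is $2i-6i\ne0$, so $\Theta$ is invertible too. The formula for $\mu$ is obtained by taking scalar products of $\Theta\mu=e_0$ with $\psi_k$. ∎

We parametrize the unknowns in (5) as follows:
$$(a,v)=(A,-jpA)+\Theta y+ge_0,\qquad g=-\frac{p\sigma}P,\qquad \sigma=\frac{P(\rho pA+\Lambda)}{1+3p^2}.\tag{11}$$
We call $y$ real if $y_{-n}=\overline{y_n}$. All our constructions commute with the corresponding conjugation.

**Theorem 2.** *There are a function $F(E,p,y,\rho)$ and an $\mathcal F$-valued map $f(E,p,y,\rho,\rho',Q)$, affine in $Q$ and holomorphic for small values of the other arguments ($y\in\mathfrak h$), with the following properties.*

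*1) Let $\tau,p,y$ satisfy on an interval, coordinatewise, the system*
$$\tau'=p,\qquad p'=F,\qquad y_n'=(kp+i\nu_n)y_n+f_n.\tag{12}$$
*Then (11) is a solution of (5). For $\rho=0$, $Q=Q_0$, the triple $(\tau_0,p_0,0)$ satisfies (12).*

*2) Up to terms of second order in $(E,p,y,\rho,\rho',Q-1)$,*
$$F=12E+\sum\alpha_k^0\nu_n^2y_n,\qquad f=(Q-1-12E)\mu.\tag{13}$$

*3) Let a solution of (5) in a disk have the form $a_k=\tilde A+b_k$, where $\tau$, $\tilde A$ and $b\in\mathfrak h$ are holomorphic and $E,p,\tilde A-1,b$ are small. Then it has the form (11), and $\|y\|\le C(\|b\|+\|b'\|)$.*

Proof. Substitute (11) into the right-hand side of (5) and use (6). The terms containing $j^2A$ cancel. The choice of $g$ and $\sigma$ gives $(g,\ j(pg+\rho pA+\Lambda))=\sigma e_2$. In view of (9), the result is
$$\sum\xi_ny_n\Theta_n+(L_2+\sigma)e_2+(0,J),\qquad J=(Q-P)a-\rho(\tilde v+g)+\mathcal R-2pL_1.$$
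The derivative of (11) is
$$-Ap'e_2+\sum y_n'\Theta_n+p'(\partial_p\Theta)y+g'e_0.$$
We therefore put $F=-(L_2+\sigma)/A$ and $y_n'=\xi_ny_n+\tilde f_n$. Since $g$ is a function of $(E,p,y,\rho)$, the two expressions coincide if
$$(\Theta+e_0g_y)\tilde f=(0,J)-F(\partial_p\Theta)y-\bigl(g_\rho\rho'-2Epg_E+Fg_p+g_y(\xi y)\bigr)e_0.\tag{14}$$

The function $g$ depends on $y$ only through $\sum E^lb_l$, and is affine in it. The coefficients of the functional $g_y$ are $O(|pE|/k)$. So $g_y$ is small on $\mathcal F$, and $g_y(\xi y)$ is a bounded functional of $y\in\mathfrak h$. The right-hand side of (14) belongs to $\mathcal G$, and Lemma 1 gives $\tilde f\in\mathcal F$. Set
$$f_n=\tilde f_n+(\xi_n-kp-i\nu_n)y_n;$$
the factor in parentheses is $O(p^2/k)$. Termwise differentiation of (11) is legitimate because $\sum|y_n'|/k$ is locally bounded on solutions of (12).

For the solution (7), equations (8) say that $p_0'=F$ and that the right-hand side of (14) vanishes. This proves 1). The linear part of that right-hand side is $(Q-1-12E)e_0$, and the linear part of $\sigma$ is $-12E$. This proves 2).

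To prove 3), let $k\to\infty$ in (4), using (6), $kb_k\to0$, the same fact for $b'$ and $b''$, and $(Wb)_k=k\sum b_j+o(k)$. The terms of order $k^2$ give $\tilde A=A$. The terms of order $k$ give
$$(1+3p^2)p'=-A\Bigl(12P\sum b_j+\rho pA+\Lambda\Bigr).$$
Put $y=S^{-1}(b,b'-jpb)$. By (10), the last equality means that $p'=F$. Hence $g-pL_2/P=pF/A=A'$. Since $v=-jpA+A'+b'-jpb$, we obtain (11). ∎

We turn to the solutions inside and outside the shell. Here $x$ plays the role of time, as in the spatial dynamics approach of [3], [7].

Let $\tilde V\in C_0^\infty(\mathbb R^d)$ be real and radial, and suppose that $-\kappa^2$ is not an eigenvalue of $-\Delta+\tilde V$. Take $\chi\in C_0^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac14,\frac14]$, and set
$$Q^R(x)=1+\kappa^2+\tilde V(R+x)+\chi(x/R)V_0(x).$$
In Lemmas 2 and 3 the numbers $X>0$ and $\kappa$ are fixed, $\kappa$ is small, and $R\to\infty$.

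**Lemma 2.** *There are disks $\mathbb D_\pm$ centered at $\pm X$ and, for large $R$, real solutions $u^R$ of (2), (3) with $Q=Q^R$, defined on $[-R,-X]$, on $[X,\infty)$ and in $\mathbb D_\pm$, with the following properties. They are regular at $r=0$, and $|u_k^R(x)|\le Ce^{-k-\gamma|x|}$ with some $\gamma>0$. For every $\varepsilon\in(0,1)$ they are holomorphic for large $R$, and converge to $U$ uniformly, on the set*
$$x\in\mathbb D_\pm,\qquad|\operatorname{Im}t|<\operatorname{Re}\tau_0(x)-\varepsilon.$$

Proof. Put $L=\tau_0(X)+2$ and $\gamma=\kappa/(2\sqrt d)$. We first work on $I_+=[X_1,\infty)$ and $I_-=[-R,-X_1]$, where $X_1$ is large. Let
$$\varpi=e^{-\gamma(x-X_1)}\ \text{ on }I_+,\qquad \varpi=\frac{\cosh\gamma r}{\cosh\gamma(R-X_1)}\ \text{ on }I_-.$$
Then $\varpi\asymp e^{-\gamma(|x|-X_1)}$ and $\Delta\varpi\le\kappa^2\varpi/4$. We use the norm $\sup\varpi^{-1}\sum e^{k(L+1)}|u_k|$. The right-hand side of (4) is cubic in this norm, with weight $\varpi^3$.

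For $k=1$ we prescribe the value $U_1(X_1)$ at $|x|=X_1$. We claim that the solution operator of this Dirichlet problem for $-\Delta+Q^R-1$ is bounded with weight $\varpi$, uniformly in $X_1$ and in large $R-X_1$. On $I_+$ this is the maximum principle. On $I_-$ let $\operatorname{supp}\tilde V\subset\{r<r_1\}$, and let $\phi$ be a solution whose right-hand side and boundary value are bounded by $\cosh\gamma r$. The maximum principle in $r\ge r_1$ gives
$$|\phi|\le C\bigl(1+\max_{r\le r_1}|\phi|\bigr)\cosh\gamma r.$$
If this maximum were unbounded as $R-X_1\to\infty$, we could divide by it and pass to a limit. The limit would be a nonzero radial solution of $(-\Delta+\tilde V+\kappa^2)\phi=0$ with $\phi=O(e^{\gamma r})$. Since $\gamma<\kappa$, it would be an eigenfunction, which is excluded. This proves the bound, hence uniqueness and solvability.

For $k\ge3$ we integrate (4) with zero Cauchy data from $r=0$ or from $r=\infty$. The integral of $|Q^R-1-\kappa^2|$ over $x$ is uniformly bounded, $\rho\ge0$, and $\rho<\gamma$ on $I_+$. Apply Gronwall's inequality to $(|u_k'|^2+(k^2-1-\kappa^2)|u_k|^2)^{1/2}$. It bounds $k|u_k|+|u_k'|$ by the integral, from the starting end, of $Ce^{\gamma|x-x'|}$ times the modulus of the right-hand side.

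Thus for a fixed large $X_1$ the contraction principle gives a solution in a small ball. The same argument applies to the limit problem $\rho=0$, $Q=Q_0$. Its only solution in that ball is $U$, because for $k\ge3$ the homogeneous equation has no decaying solutions. By the Arzelà–Ascoli theorem each $u_k^R$ therefore tends to $U_k$ locally in $C^1$. Consequently the Cauchy data at $\pm X_1$ converge in the norm $\sum e^{kL}(k|u_k|+|u_k'|)$.

We continue the solution from $X_1$ to $X$; the other side is treated in the same way. We may assume that $\tau_0(X_1)>L+1$. Define $X_2\in(X+1,X_1)$ by $\tau_0(X_2)=L+\varepsilon$. Let $\lambda=L$ on $[X_2,X_1]$, and let $\lambda=\tau_0-\varepsilon$ on the convex hull of $X_2$ and $\mathbb D_+$. The functions $\phi_k^\pm=e^{k\lambda}(u_k'\pm iku_k)$ satisfy
$$(\phi_k^\pm)'=k(\lambda'\pm i)\phi_k^\pm+\mathcal P_k(x,\phi).$$
Here $\mathcal P$ is a polynomial map of $\ell_1$ with holomorphic coefficients, which converge as $R\to\infty$.

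Since $p_0\ge p_0(X)>0$ on $[X,X_2]$, we can take $\mathbb D_+$ so small, independently of $\varepsilon$, that both functions $\operatorname{Re}(\lambda\pm ix)$ decrease along every segment from $X_2$ to $\mathbb D_+$. On $[X_2,X_1]$ they are constant. So the exponential factors in Duhamel's formula have modulus at most $1$, and $U$ has bounded norm. Successive approximations and Gronwall's inequality give the continuation and its convergence to $U$. ∎

The next lemma shows that the pole of $U$ persists. The complete expansion at such a singularity contains logarithms in general (cf. [14]), but we need only its first two terms.

**Lemma 3.** *In fixed smaller disks about $\pm X$ we have $u_k^R=e^{-k\tau^R}(A^R+b_k^R)$, where $\tau^R,A^R,b^R$ are holomorphic and are real for real $x$. Uniformly in these disks, $\tau^R\to\tau_0$, $A^R\to(1+p_0^2)^{1/2}$ and $\|b^R\|\to0$.*

Proof. We consider the disk about $X$. Take $\zeta=1/u$ as an independent variable and write $t=T(x,\zeta)$. Put
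$$\phi=1/T_\zeta,\qquad \vartheta=T_x,\qquad \beta=\phi^2(1-\vartheta^2)-\tfrac12.$$
In terms of $\zeta(t,x)$, equation (2) reads
$$\zeta(\zeta_{tt}-\zeta_{xx}-\rho\zeta_x)=2(\zeta_t^2-\zeta_x^2)-1+Q\zeta^2.$$
Since $\zeta_t=\phi$ and $\zeta_x=-\vartheta\phi$, we obtain
$$\beta_\zeta-\frac{4\beta}\zeta=2Q\zeta-2(\vartheta\phi)_x-2\rho\vartheta\phi,\qquad \vartheta_\zeta=(1/\phi)_x,\qquad \phi=\sqrt{\frac{\beta+1/2}{1-\vartheta^2}}.\tag{15}$$
For $U$ these functions are holomorphic near $(X,0)$, say for $|x-X|\le2r_0$ and small $\zeta$, and $T=i\tau_0+\sqrt{2(1+p_0^2)}\,\zeta+O(\zeta^2)$.

Let $\zeta_0=-i\varepsilon_0$, where $\varepsilon_0>0$ is small. By Lemma 2, the functions $T,\beta,\vartheta$ corresponding to $u^R$ are defined, and converge, near every compact part of the segment $[\zeta_0,0)$. We continue them to the sector
$$0<|\zeta|\le\varepsilon_0,\qquad|\arg(\zeta/\zeta_0)|\le2\pi$$
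on the Riemann surface of the logarithm.

Join $\zeta_0$ to $\zeta$ by a circular arc followed by a radial segment, and let $\ell(\zeta)\le8\varepsilon_0$ be the length of this path. Let $w$ be the difference between $(\beta,\vartheta)$ and the same pair for $U$. Integration of (15) along the path gives an integral equation for $w$, in which the kernels $(\zeta/\zeta')^4$ and $1$ are bounded by $1$. Following [15], we use the norm
$$\sup_{\mathfrak d>0}\bigl(|w|+\mathfrak d^{1/2}|w_x|\bigr),\qquad \mathfrak d=r_0-|x-X|-M\ell(\zeta),$$
on holomorphic functions. In a small ball the integrand has Lipschitz constant $C\mathfrak d^{-1/2}$. By Cauchy's inequality its $x$-derivative has Lipschitz constant $C\mathfrak d^{-3/2}$. Since $\mathfrak d$ decreases along the path at the rate $M$, the integral operator has Lipschitz constant $C/M$.

Fix a large $M$ and then $\varepsilon_0<r_0/(16M)$. The free term tends to zero as $R\to\infty$. Hence $w$ exists in the whole sector for $|x-X|<r_0/2$ and tends to zero. By uniqueness it continues the functions given by $u^R$. We recover $T$ by integrating $1/\phi$.

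On a smaller disk the right-hand sides of the two differential equations in (15) are bounded. So $\beta=O(\zeta)$ and $\vartheta=\vartheta_0(x)+O(\zeta)$. By Cauchy's inequality, on a still smaller disk these right-hand sides are functions of $x$ plus $O(\zeta)$. Integrating again we find
$$T=i\tau^R(x)+\sqrt2A^R(x)\zeta+T_2(x)\zeta^2+O(\zeta^3),$$
uniformly in $R$. This defines $\tau^R$ and $A^R$, and they have the stated limits.

Put $s=t-i\tau^R(x)$. Rouché's theorem allows us to invert the last relation for $0<|s|<\varepsilon_1$, $|\arg(is)|<\pi$, where $\varepsilon_1$ does not depend on $R$. We get
$$u^R=\frac{\sqrt2A^R}s+B^R(x)+O(s).$$
Thus the function $u^R-\sqrt2A^R/\sin s$ and its $s$-derivative are uniformly bounded near $s=0$ in $\operatorname{Im}s\le0$.

Near the other points of the segment $-\pi/2\le s\le\pi/2$ the function $U$ is holomorphic, and the curves $t-i\tau_0(x)=\mathrm{const}$ are noncharacteristic. Apply the Cauchy–Kovalevskaya theorem with data on such a curve at distance $2\varepsilon$ below the segment. By Lemma 2, for large $R$ the radius of existence and the bound of the solution do not depend on $\varepsilon$. For small $\varepsilon$ this continues $u^R$ across the segment with a uniform bound.

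Since $u^R$ changes sign under $t\to t+\pi$, the function $u^R-\sqrt2A^R/\sin s$ and its derivative are uniformly bounded in $-1\le\operatorname{Im}s\le0$. By Vitali's theorem and dominated convergence, on the real $s$-axis it tends to $\sqrt{2(1+p_0^2)}/\sin(s+2i\tau_0)$ in $H^1(0,2\pi)$. Its Fourier coefficient at $e^{-iks}$ is $2\sqrt2\,i\,(e^{k\tau^R}u_k^R-A^R)$, and the limit has no such harmonics. Hence $b^R(x)$ is uniformly bounded in $\mathfrak h$ and tends to zero. Being holomorphic, it does so locally uniformly. Finally, $e^{-2\tau^R}=\lim u_{k+2}^R/u_k^R$ is real for real $x$, and so are $A^R$ and $b^R$. ∎

It remains to join the two solutions. This is a control problem for (12) in which $Q$ is the control. As in the theory of bilinear control [16], we reduce it to a moment problem and use an $L_2$ estimate of exponential sums to handle the fact that $\mu\notin\mathfrak h$. On the real axis, however, the factors $e^{k\tau(x)}$ make this moment problem ill posed. We pose it on complex arcs along which the exponentials $e^{k(\tau\pm ix)}$ have constant modulus.

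**Lemma 4.** *Let a curve $\mathcal C$ of length at most $\ell$ lie in $\operatorname{Re}\zeta\le0$ and consist of two graphs of 1-Lipschitz functions, each over one of the coordinate axes. Then*
$$\Bigl\|\sum c_ke^{k\zeta}\Bigr\|_{L_2(\mathcal C)}\le C(\ell)\|c\|_{\ell_2},\qquad \sum_k\Bigl|\int_{\mathcal C}\phi\,e^{k\zeta}d\zeta\Bigr|^2\le C(\ell)^2\|\phi\|^2_{L_2(\mathcal C)}.$$

Proof. The image of arc length under $\zeta\mapsto e^\zeta$ is a measure on the closed unit disk which gives mass at most $C(\ell)\varepsilon$ to each disk of radius $\varepsilon$ centered on the circle. By Carleson's theorem [17], the $L_2$ norm of a polynomial with respect to such a measure is bounded by a constant times its Hardy $H^2$ norm. This is the first inequality, and the second is dual to it. ∎

The function
$$G_0(s)=\exp\bigl(-(1-s)^{-1/2}-(1+s)^{-1/2}\bigr)$$
is holomorphic in $|\operatorname{Re}s|<1$, is smooth in the closed strip, and vanishes to infinite order at $\pm1$. To the indices $n$ we adjoin two indices $0$ and $1$, and put
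$$w_0^0=1,\quad w_1^0=x/X,\quad w_n^0=e^{i\nu_nx},\qquad \Gamma_{nm}=\int_X^{-X}G_0(x/X)\,w_m^0\,\overline{w_n^0}\,dx.$$
The numbers $\nu_n$ are separated from each other and from zero, and the Fourier transforms of $G_0$ and $sG_0$ decrease rapidly. By Schur's test, as $X\to\infty$ the matrix $-\Gamma/X$ tends in operator norm to a diagonal matrix with entries $\int G_0$ and $\int s^2G_0$. We now fix an absolute constant $X$ for which $-\Gamma$ is bounded below by a positive number. All principal submatrices of $\Gamma$ then have uniformly bounded inverses.

**Lemma 5.** *Let $\eta$ be sufficiently small and let $0<\delta\le\eta^3$. Suppose that $|\rho|+|\rho'|\le\delta$ for $|x|\le2X$, that $X_+=X$, $|X_-+X|\le\delta$, and that real data $\tau_*,p_\pm,y^\pm$ satisfy*
$$|\tau_*-\tau_0(X_\pm)|+|p_\pm-p_0(X_\pm)|+\|y^\pm\|\le\delta.$$
*Then there is a real function $q\in C^\infty(\mathbb R)$, supported in $[X_-,X_+]$, with $\|q\|_{C^m}\le C(m,\eta)\delta$ for all $m$, such that system (12) with $Q=Q_0+q$ has a real solution on $[X_-,X_+]$ taking the values $(\tau_*,p_\pm,y^\pm)$ at $X_\pm$. This solution differs from $(\tau_0,p_0,0)$ by $O(\delta)$.*

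Proof. Until the last step, constants depend only on $X$, and $o(1)$ refers to $\eta\to0$, $K\to\infty$.

1) *The truncated problem.* We put $y_n=0$ for $|n|>K$ and retain in (12) only the equations with $|n|\le K$. Set
$$G(x)=G_0\Bigl(\frac{2x-X_+-X_-}{X_+-X_-}\Bigr),\qquad \lambda_\pm=\tau-\tau_*\pm ix,\qquad w_n=e^{k(\tau-\tau_*)+i\nu_nx},$$
$$q=G(x)\Bigl(c_0+c_1\frac xX+\sum_{3\le|n|\le K}c_nw_n\Bigr).\tag{16}$$
Here $c_0,c_1$ are real, $c_{-n}=\overline{c_n}$, and the $\ell_2$ norm $|c|$ is at most $C_0\delta$. The constant $C_0$ will be fixed later, before $\eta$.

Substituting (16) into (12) gives a closed finite system of ordinary differential equations. Its coefficients are holomorphic for $X_-<\operatorname{Re}x<X_+$, $|x|<2X$, and continuous up to the boundary. We solve it from $X_+$ with the truncated data $(\tau_*,p_+,y^+)$ in the domain
$$\Omega=\{s_*\le\operatorname{Re}x\le X_+,\ \ |\operatorname{Im}x|\le h(\operatorname{Re}x)\},\qquad \operatorname{Re}\tau(s+ih(s))+h(s)=\tau_*.$$
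Here $s_*$ is the first zero of $h$ to the left of $X_+$, and $s_*=X_-$ if there is no such zero in $[X_-,X_+)$.

2) *Existence in $\Omega$.* Suppose that the solution has been constructed in the part $\operatorname{Re}x\ge s$ of $\Omega$, and that there
$$D:=\sup\bigl(|\tau-\tau_0|+|p-p_0|+\|y\|\bigr)\le\eta^2.$$
By (13), $\tau''=12\eta+O(\eta^2)$. Hence $p$, $h$ and $h'$ are $O(\eta)$. The function $\operatorname{Re}\lambda_+$ vanishes on the lower boundary arc and decreases upwards. The function $\operatorname{Re}\lambda_-$ vanishes on the upper arc and decreases downwards. Since $Q_0=1+O(\eta)$, Theorem 2 gives
$$\|f-q\mu\|_{\mathcal F}\le C(\delta+\eta D+\eta|q|),\qquad \Bigl|F-p_0'-\sum\alpha_k^0\nu_n^2y_n\Bigr|\le C(\delta+\eta D).\tag{17}$$

For $n>0$ we join $X_+$ to $x$ by a path that follows the lower arc and then goes vertically. For $n<0$ we use the upper arc. Then
$$y_n(x)=\frac{w_n(x)}{w_n(X_+)}y_n^++\int_{X_+}^x\frac{w_n(x)}{w_n(x')}f_n(x')\,dx'.\tag{18}$$
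For $n=\pm k$ we have $w_n=e^{k\lambda_\pm}+O(1/k)$ in $\Omega$. On the path,
$$\frac{w_n(x)}{w_n(x')}=e^{k(\lambda_\pm(x)-\lambda_\pm(x'))}+O(1/k),$$
and the exponent has nonpositive real part. As $\lambda_\pm'=\pm i+O(\eta)$, Lemma 4 applies to the images of these paths and of the real segment.

Its first inequality gives $\|q\|_{L_2}\le C|c|$ on each of them. We apply its second inequality to the part of $f$ proportional to $1/n$, and Minkowski's inequality to the part lying in $\mathfrak h$. The $\mathfrak h$-norm of the integral in (18) is then at most $C$ times the sum of the $L_2$ norms of $\|f\|_{\mathcal F}$ on the two paths. So $\|y\|\le C(\delta+\eta D+|c|)$. Integrating the second inequality in (17), we conclude that
$$D\le C(\delta+|c|)<\eta^2/2.\tag{19}$$

The system is finite-dimensional. Local existence and the implicit function theorem for $h$ therefore allow us to decrease $s$, and (19) shows that we can continue up to $s_*$. By (19) and the convexity of $\tau$, we have $s_*=-X+o(1)$. The solution and $s_*$ depend continuously on $c$, since $\tau'\ne0$ near $-X$.

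3) *The moments.* Let $\mathcal C_n$ be the lower arc for $n>0$ and the upper arc for $n<0$, both starting from $X_+$. Put
$$M_n=\int_{\mathcal C_n}\frac q{w_n}dx,\qquad M_0=\int_{X_+}^{s_*}q\,dx,\qquad M_1=\int_{X_+}^{s_*}\frac xXq\,dx.$$
We claim that
$$M=\Gamma c+o(1)|c|\quad\text{in }\ell_2,\tag{20}$$
where $\Gamma$ is truncated at $K$. Substituting (16), we write $M$ as a matrix applied to $c$. Each entry tends to the corresponding entry of $\Gamma$, and we must check convergence in norm.

Let $n,m\ge3$. On the lower arc $\theta=-i\lambda_+$ is a real parameter, with $x=\theta+O(\eta)$ and $dx/d\theta=1+O(\eta)$. Also
$$w_m=e^{i\nu_m\theta}+O(\eta/m),\qquad 1/w_n=e^{-i\nu_n\theta}+O(\eta/n).$$
The weight $G\,dx/d\theta$, extended by zero, tends uniformly to $G_0(\theta/X)$. By Bessel's inequality this block converges in norm. The block $n,m\le-3$ is its conjugate.

Now let the signs of $n,m$ be opposite, or let exactly one index be $0$ or $1$. The integrand has the form $\tilde Ge^\psi$, where $\tilde G$ is $G$ or $xG/X$ and $e^\psi$ is bounded. With $N=|n|+|m|$ we have $|\psi'|\ge N/2$ and $|\psi''|\le C\eta N$. The function $\tilde G$ is $o(1)$ at both ends of the path. We integrate by parts, and then once more in the term containing $\tilde G'$. The entry is $O(N^{-2})+o(1)N^{-1}$. The Hilbert matrix $1/N$ is bounded, so these entries also converge in norm. This proves (20).

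4) *The choice of $c$.* Let $x_n$ be the left end of $\mathcal C_n$. We measure the mismatch at the left end by
$$\Phi_n=n\Bigl(\frac{y_n(x_n)}{w_n(x_n)}-y_n^-e^{-i\nu_nX_-}\Bigr),$$
$$\Phi_0=(p-p_0)(s_*)-\bigl(p_--p_0(X_-)\bigr),\qquad \Phi_1=(\tau-\tau_0)(s_*)-\bigl(\tau_*-\tau_0(X_-)\bigr).$$
The vector $\Phi$ has the same symmetry as $c$. We write $\approx$ for equality up to $O(\delta)+o(1)|c|$, in $\ell_2$ for sequences. By (17)–(19),
$$\Phi_n\approx n\mu_nM_n.$$

For the other two coordinates put
$$\hat p=p-p_0+\sum i\alpha_k^0\nu_ny_n,\qquad \hat\tau=\tau-\tau_0+\sum\alpha_k^0y_n.$$
Summing over all $n$, we have
$$\sum\alpha_k^0\mu_n=0,\qquad \sum i\alpha_k^0\nu_n\mu_n=-3\sum_{k\ge3}\frac1{k^2-4}=-1.$$
Therefore (12) and (17) give $\hat p'\approx-q$ and $\hat\tau'\approx\hat p$ in $L_2(s_*,X_+)$. Hence $\hat p(s_*)\approx-M_0$ and $\hat\tau(s_*)\approx X(M_0+M_1)$.

For each fixed $n$ we have $y_n(s_*)\approx e^{-i\nu_nX}\mu_nM_n$, because $x_n$ and $s_*$ tend to $-X$. The coefficients $\alpha_k^0\nu_n$ are $O(1/k)$, so by (19) the tails of the sums in $\hat p$ and $\hat\tau$ are uniformly small compared with $\delta+|c|$. Consequently,
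$$\Phi_0\approx-M_0-\sum i\alpha_k^0\nu_ne^{-i\nu_nX}\mu_nM_n,\qquad \Phi_1\approx X(M_0+M_1)-\sum\alpha_k^0e^{-i\nu_nX}\mu_nM_n.$$

The numbers $|n\mu_n|$ lie between $1/4$ and $2$. Thus $\Phi\approx\mathcal D\Gamma c$, where $\mathcal D$ is a triangular matrix independent of $c$ whose inverse is bounded uniformly in $K$. Fix $C_0$ large, and then take $\eta$ small and $K$ large. The continuous map
$$c\mapsto c-(\mathcal D\Gamma)^{-1}\Phi(c)$$
takes the ball $|c|\le C_0\delta$ into itself. By Brouwer's theorem $\Phi(c)=0$ for some $c$.

If $s_*>X_-$, then $\tau(s_*)=\tau_*$, and $\Phi_1=0$ gives $\tau_0(s_*)=\tau_0(X_-)$. This is impossible, since $\tau_0$ is strictly monotone near $-X$. So $s_*=X_-$, and now $\Phi_1=0$ gives $\tau(X_-)=\tau_*$. Both arcs therefore end at $X_-$. The remaining equations say that $p(X_-)=p_-$ and $y_n(X_-)=y_n^-$ for $|n|\le K$.

5) *The limit $K\to\infty$.* Now $\eta$ is fixed. For $x\in(X_-,X_+)$ let $\mathfrak d$ be its distance to the ends of the interval. Since $\tau''\asymp\eta$, the domain $\Omega$ contains a disk about $x$ of radius $\eta\mathfrak d/C$, on which $\operatorname{Re}\lambda_\pm\le-\eta\mathfrak d/C$. Cauchy's inequalities for (16) give
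$$|q^{(m)}(x)|\le C(m,\eta)\,\delta\exp(-\mathfrak d^{-1/2}/C),$$
uniformly in $K$. Along a subsequence, $q$ extended by zero converges in $C^\infty$, and $\tau$, $p$ and each $y_n$ converge uniformly on $[X_-,X_+]$.

At each interior point Cauchy's inequality bounds $y'$ in $\mathfrak h$. Then (12) gives $y_n=O(n^{-2})$, so $y$ converges there in the norm of $\mathfrak h$. We may therefore pass to the limit in the integrated form of (12). ∎

We can now prove the result announced at the beginning.

**Theorem 3.** *There is an absolute constant $\omega_0<1$ with the following property. Let $d\ge1$, let $V_*\in C_0^\infty(\mathbb R^d)$ be real and radial, and let $\omega\in(\omega_0,1)$ be such that $\omega^2$ is not an eigenvalue of $-\Delta+1+V_*$. Then for every $m$ there is a radial potential $V\in C_0^\infty(\mathbb R^d)$ with*
$$V\ge V_*,\qquad \|V-V_*\|_{C^m}\le C_{m,d}(1-\omega)^2,$$
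*for which equation (1) has a real radial solution of class $C^\infty$ with least period $2\pi/\omega$ in time. This solution and all its derivatives decay exponentially as $|\mathbf x|\to\infty$.*

Proof. Choose $\omega_0$ so that $\eta$ is small enough for Theorems 1, 2 and Lemmas 2, 3, 5. Apply Lemmas 2 and 3 with $\tilde V(r)=\omega^{-2}V_*(r/\omega)$.

Put $X_+=X$ and $\tau_*=\tau^R(X)$. Since $\tau_0$ is even and $p_0(-X)\ne0$, there is a point $X_-$ with $\tau^R(X_-)=\tau_*$, and $X_-\to-X$ as $R\to\infty$. By Lemma 3 and part 3) of Theorem 2, the Cauchy data of $u^R$ at $X_\pm$ have the form (11). They satisfy the hypotheses of Lemma 5 with some $\delta=\delta(R)\to0$.

Let $q$ be the function given by that lemma and put $Q=Q^R+q$. On $[X_-,X_+]$ we have $Q=Q_0+q$. There Lemma 5 and part 1) of Theorem 2 give a solution of (4) with the same Cauchy data at $X_\pm$ as $u^R$. Together the three pieces form a real solution of (4) for all $r\ge0$, regular at the origin, with $|u_k|\le Ce^{-k-\gamma|x|}$.

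By elliptic regularity applied to (4), every derivative of $u_k$ satisfies the same bound multiplied by a power of $k$. Hence (3) is a smooth exponentially localized solution of (2). Its first harmonic is close to that of $U$ near $x=X$, so its least period is $2\pi$.

Returning to the original variables, we find
$$V(\mathbf x)-V_*(\mathbf x)=\omega^2\bigl(\chi(x/R)V_0(x)+q(x)\bigr),\qquad x=\omega|\mathbf x|-R.$$
By Theorem 1, $V_0>0$ and $\|V_0\|_{C^m}\le C_m\eta^2$, where $\eta=O(1-\omega)$. The function $q$ is supported in $[-2X,2X]$ and tends to zero in $C^m$ as $R\to\infty$. Both inequalities of the theorem therefore hold for large $R$. ∎

The operator $-\Delta+1+V_*$ has finitely many eigenvalues in $(0,1)$, so $\omega$ can be taken arbitrarily close to $1$. This gives the density stated in the abstract. For $V_*=0$ we obtain $V\ge0$, and the linear operator has no bound states.

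The potential in Theorem 3 depends on $\omega$ and satisfies infinitely many conditions, so there is no conflict with the generic results of [5], [6]. The theorem does not decide the case $V\equiv0$.

&nbsp;
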